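\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\title{Maximal averages over hypersurfaces:\\ optimal curvature damping and the convex case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and statement of results}

Let $S\subset\R^{n+1}$, $n\ge2$, be a smooth hypersurface with surface measure $\sigma$, and let $\phi\ge0$ be a smooth function with compact support in $S$. Our subject is the $L^p$ boundedness of
\begin{equation}
Mf(x)=\sup_{t>0}\Big|\int_S f(x-ts)\,\phi(s)\,d\sigma(s)\Big|.
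\end{equation}
If $k$ principal curvatures are nonzero at every point, then $M$ is bounded for $p>\frac{k+1}{k}$. This is due to Stein [St] for the sphere, to Greenleaf [Gr] for $k\ge2$, and to Sogge [So], following Bourgain [Bo], for $k=1$. For degenerate surfaces in $\R^3$ there is a detailed theory [IkKeMu], [BuDeIkMu], [BuIkMu]. Much less is known in higher dimensions, particularly for $p\le2$.

The main general tool has been damping. Sogge and Stein [SoSt] multiplied $\sigma$ by a high power of the Gaussian curvature $K$, and deduced that $M$ is bounded for some finite $p$ if $K$ has no zero of infinite order. Greenblatt [G] built damping factors from the Newton polyhedron. He obtained sharp results for a large class of surfaces when $p>2$, and showed that a $2\times2$ Hessian determinant can replace $K$ in the Sogge--Stein theorem.

These papers leave open how much damping is needed. The natural guess is that the factor $|K|^{1/(n+1)}$ restores the full range $p>\frac{n+1}{n}$. Marletta [Ma] proved the planar version for a class of curves. Lee and Oh [LeO] proved it for convex analytic hypersurfaces of finite type with $2\le n\le4$, by way of the decay of the Fourier transform of $|K|^{1/2}\sigma$. That decay estimate is false in general, even for convex analytic hypersurfaces [CoDiMaMu].

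We prove the optimal damping theorem for every smooth hypersurface in every dimension, with no convexity, analyticity or finite type assumption. The same method proves the conjecture of Iosevich, Sawyer and Seeger on convex hypersurfaces.

\begin{definition}
For $1\le k\le n$, let $K_k(s)$ be the product of the $k$ largest absolute values of the principal curvatures of $S$ at $s$, so that $K_n=|K|$. For $\alpha\ge0$ put
\begin{equation}
M_{k,\alpha}f(x)=\sup_{t>0}\Big|\int_S f(x-ts)\,K_k(s)^\alpha\phi(s)\,d\sigma(s)\Big|,\qquad M_{k,0}=M.
\end{equation}
\end{definition}

We measure the vanishing of $K_k$ by the condition
\begin{equation}\label{int}
\int_S K_k^{-\gamma}\,\phi\,d\sigma<\infty,
\end{equation}
which is automatic when $\gamma=0$.

\begin{theorem}\label{main}
Let $S$ be any smooth hypersurface, let $1\le k\le n$, and let $\frac{k+1}{k}<p<\infty$.

\noindent{\bf a)} $M_{k,\alpha}$ is bounded on $L^p$ if $\alpha>\frac1{kp}$. In particular, the maximal operator damped by $|K|^{1/(n+1)}$ is bounded for all $p>\frac{n+1}{n}$.

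\noindent{\bf b)} If \eqref{int} holds for some $\gamma>0$, then $M$ is bounded on $L^p$ for $p>\frac1k\big(k+1+\frac1\gamma\big)$.

\noindent{\bf c)} More generally, if $\alpha,\gamma\ge0$ are not both zero and \eqref{int} holds, then $M_{k,\alpha}$ is bounded on $L^p$ for
\begin{equation}\label{range}
p>\frac{1+(k+1)\gamma}{k(\alpha+\gamma)}.
\end{equation}
\end{theorem}

For convex hypersurfaces we get a bound in terms of the contact with tangent lines at a single point.

\begin{definition}
Suppose that $S$ is convex near $y\in S$. For $1\le j\le n$, let $a_j\in\{2,3,\dots,\infty\}$ be the least $a$ for which some $j$-dimensional space of tangent lines at $y$ consists of lines having order of contact at most $a$ with $S$. We call $(a_1,\dots,a_n)$ the \emph{multitype} at $y$, and put
\[
\nu_j=\frac1{a_j}+\dots+\frac1{a_n}\quad(1\le j\le n),\qquad \nu_{n+1}=0 .
\]
\end{definition}

\begin{theorem}\label{convex}
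Let $S$ be smooth and convex near $y$, with $a_1<\infty$. If $\phi$ is supported close enough to $y$, then $M$ is bounded on $L^p$ for
\begin{equation}\label{iss}
p>\max_{1\le j\le n+1}\ \frac{j}{j-1+\nu_j}.
\end{equation}
\end{theorem}

The range \eqref{iss} arose in the work of Nagel, Seeger and Wainger [NaSeWa] on model surfaces. Iosevich, Sawyer and Seeger [IoSaSe] conjectured it for all convex hypersurfaces of finite line type ($a_n<\infty$), and proved it for $n=2$. For finite line type the part $p>2$ is due to Iosevich and Sawyer [IoSa2].

None of the exponents in these two theorems can be lowered.

\begin{theorem}\label{sharp}
Let $S$ be the graph of $g$, and let $\phi$ be positive at $(0,g(0))$.

\noindent{\bf a)} Let $g(u)=1+(u_k-u_1^2-\dots-u_{k-1}^2)^m$, where $m$ is an integer and $e=km-k-1>0$. Then \eqref{int} holds for all $\gamma<1/e$, and $M_{k,\alpha}$ is unbounded for $p<m/(1+\alpha e)$. This is the value of the right side of \eqref{range} at $\gamma=1/e$. For $\alpha>0$ it tends to $1/(k\alpha)$ as $m\to\infty$.

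\noindent{\bf b)} Let $g(u)=1+\sum_{a_i<\infty}u_i^{a_i}$, where $a_1\le\dots\le a_n$ are even or infinite. Then $M$ is unbounded for every $p$ less than the right side of \eqref{iss}. In particular, for $g=1+u_1^2+\dots+u_k^2$ every $M_{k,\alpha}$ is unbounded for $p<\frac{k+1}{k}$.
\end{theorem}

\noindent{\bf Examples.}

\noindent{\bf Example 1.} Suppose that at each point of $\supp\phi$ some $k\times k$ minor of the Hessian of a graphing function vanishes to order at most $e\ge1$. Then \eqref{int} holds for $\gamma<1/e$, so $M$ is bounded for $p>(k+1+e)/k$. By Theorem \ref{sharp}, this is the best bound in terms of $k$ and $e$ whenever $k$ divides $e+1$. The case $k=n$ is a sharp form of the theorem of [SoSt], and the case $k=2$ is a sharp form of Corollary 1.4 of [G].

\noindent{\bf Example 2.} Take $k=n$ and $m$ even in Theorem \ref{sharp}a). In the vertical direction, the Fourier transform of $|K|^{1/2}\phi\,\sigma$ decays only to order $(1+\frac e2)/m=\frac n2-\frac{n-1}{2m}$. So already in $\R^3$, Theorem \ref{main}a) holds for surfaces on which the corresponding Fourier decay estimate fails.

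\noindent{\bf Example 3.} For a convex hypersurface in $\R^4$ of multitype $(2,2,m)$, the range \eqref{iss} is $p>\max(\frac43,\frac{3m}{2m+1})$. In any dimension, \eqref{iss} is the spherical range $p>\frac{n+1}{n}$ exactly when $a_n\le n+1$.

\medskip
Finally we turn to the conjecture of Stein and Iosevich--Sawyer (see [IoSa1], [G]). It asserts that if
\begin{equation}\label{decay}
|\widehat{\phi\,\sigma}(\xi)|\le C(1+|\xi|)^{-\beta},\qquad 0<\beta\le\tfrac12,
\end{equation}
then $M$ is bounded for $p>1/\beta$. For surfaces in $\R^3$ see [IkKeMu]. Oh [O] proved the case $\beta=\frac12$ in all dimensions. For $\beta<\frac12$ he obtained boundedness above an exponent that grows with the type of $S$, and the type can be as large as $n/\beta$. We remove this dependence on the dimension.

\begin{theorem}\label{sis}
Suppose that \eqref{decay} holds.

\noindent{\bf a)} For every smooth hypersurface, $M$ is bounded on $L^p$ for $p>\frac1\beta+2$.

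\noindent{\bf b)} If $S$ is convex near $y$ and $\phi(y)>0$, then the maximal operator of any cutoff supported close enough to $y$ is bounded on $L^p$ for $p>\frac1\beta$.
\end{theorem}

Thus the conjecture, in the local form stated in [G], holds for all smooth convex hypersurfaces, and in general it holds up to an additive constant $2$. We do not prove it in full, and we do not treat endpoint exponents.

\section{Outline of method}

Use a partition of unity and linear changes of variables; the latter change $K_k$ only by bounded factors. We may then assume that $S=\{(z+u,g(u))\}$, where $z\in\R^n$ is fixed, $g$ is smooth on $2U$, and $U$ is the closed unit ball. The cutoff becomes a smooth function $\psi\ge0$ supported in $U'=\frac12U$. The curvature $K_k$ is comparable to
\[
W_g=\Big(\sum\big(k\times k\text{ minors of }g''\big)^2\Big)^{1/2}.
\]
We must show that, at vertical frequency $\lambda$, the averaging operators have space-time norm $\lambda^{-\zeta}$ for some $\zeta>1/p$. This is known where $W_g$ is bounded below.

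We cover the zero set of $W_g$ by small ellipsoids, on each of which $g$ is within a small number $h$ of an affine function. We rescale each of them to $U$ and repeat. Each ellipsoid has a cost, computed from its shape and from $h$. The iteration converges if the total cost of one step is less than a constant depending only on $n$. By compactness, it is enough to find such a cover for each individual polynomial, with no uniformity.

Two shapes suffice. A hypersurface in the $u$ variables is covered by tangent plates of dimensions $h^{1/2}\times\dots\times h^{1/2}\times h$, at total cost $h^{1-\alpha-\zeta}$. An open set on which the Hessian has constant rank less than $k$ is covered by neighborhoods of the flat fibers of the gradient map. These pieces have essentially disjoint frequency supports, and their total cost is at most $h^{k\alpha-\zeta}$. The two exponents agree when $\alpha=\frac1{k+1}$, and they are then positive for all $\zeta<\frac k{k+1}$. For convex surfaces we use the caps of Bruna, Nagel and Wainger [BrNaWa] instead.

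The frequency supports are disjoint only if the amplitude is smooth enough, and $W_g^\alpha$ is not. Here we use the positivity of the maximal operator. In each range of frequencies we replace $W_g^\alpha$ by a different smooth majorant, obtained by stopping the iteration. These majorants decrease as the frequency increases, so the estimates can be chained together. This is how we avoid the obstruction in Example 2.

Repeated affine rescaling of the region where the Hessian is degenerate was used for decoupling by Li and Yang [LiY]. Decomposition by the size of $g''$, combined with Taylor approximation on small balls, appears in [O].

\section{Preliminary lemmas and the proof of Theorem \ref{sharp}}

In this section and the next we allow $n=1$, and we fix $1\le k\le n$ and $\frac{k+1}k<p<\infty$. Constants may depend on these parameters, on $z$, and on bounds for the derivatives of $g$. For a bounded amplitude $b$ supported in $U$, put
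\[
A_t[g,b]f(x)=\int f\big(x'-t(z+u),\,x_{n+1}-tg(u)\big)\,b(u)\,du,\qquad x=(x',x_{n+1}).
\]
Fix a smooth even function $0\le\chi\le1$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $Q_{\le\lambda}$ have the Fourier multiplier $\chi(\xi_{n+1}/\lambda)$. Put $Q_\lambda=Q_{\le\lambda}-Q_{\le\lambda/2}$ and $\tilde Q_\lambda=Q_{\le2\lambda}-Q_{\le\lambda/4}$, so that $Q_\lambda\tilde Q_\lambda=Q_\lambda$. Define
\[
N(g,b,\lambda)=\big\|A_t[g,b]Q_\lambda\big\|_{L^p(\R^{n+1})\to L^p(\R^{n+1}\times[1,2])}.
\]
This number is at most $C\|b\|_1$. It does not depend on $z$, since we may translate $x$ for each $t$.

Given $c\in\R^n$, an invertible matrix $L$ and $h>0$, write $B=(c,L,h)$, $B(u)=c+Lu$, and
\[
g_B(u)=h^{-1}\big(g(c+Lu)-g(c)-\nabla g(c)\cdot Lu\big).
\]
The linear map $(u,s)\mapsto(Lu,\nabla g(c)\cdot Lu+hs)$ takes the graph of $g_B$ to a translate of the graph of $g$, and it multiplies vertical vectors by $h$. Hence, for $b$ supported in $B(U)$,
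\begin{equation}\label{scale}
N(g,b,\lambda)=|\det L|\,N(g_B,\,b\circ B,\,\lambda h).
\end{equation}
If $u=(u',u'')$ is a splitting of the variables, Minkowski's inequality gives
\begin{equation}\label{slice}
N(g,b,\lambda)\le\int N\big(g(\cdot,u''),b(\cdot,u''),\lambda\big)\,du''.
\end{equation}

\begin{lemma}\label{nondeg}
There is $\zeta_0=\zeta_0(k,p)>1/p$ with the following property. Let $0<\kappa\le1$, let $W_g\ge\kappa$ on $\supp b\subset U'$, and let $\|b\|_{C^m}\le C_m\kappa^{-m}$ for all $m$. Then $N(g,b,\lambda)\le C\kappa^{-C}\lambda^{-\zeta_0}$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
First suppose that $n=k$ and $|\det g''|\ge\frac12$ on $U$. Stationary phase gives the bound $C\lambda^{-k/2}$ on $L^2$, and the operators are bounded on $L^1$ and $L^\infty$. For $k\ge2$, interpolation gives $\zeta_0=k\min(\frac1p,1-\frac1p)>\frac1p$.

For $k=1$ we use local smoothing for averages over plane curves of nonzero curvature, which goes back to [MocSeSo]. In the form given in [O, Theorems 1.3 and 2.1], it says that $N\le C_\eps\lambda^{-1/3+\eps}$ when $p=6$, with a constant depending on finitely many derivatives of $g$ and $b$. Interpolating with $p=2$ and $p=\infty$ gives $\zeta_0>1/p$ for all $2<p<\infty$. In either case the constant is at most a multiple of one fixed norm $\|b\|_{C^m}$.

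In general, split $b$ smoothly into $O(\kappa^{-2n})$ pieces, each supported within distance $\eta_1\kappa^2$ of a point $u_0\in\supp b$. The $k$ largest eigenvalues of $g''(u_0)$ have moduli between $c\kappa$ and $C$. Let $H$ be the restriction of $g''(u_0)$ to the span of the corresponding eigenvectors, and freeze the orthogonal variables by \eqref{slice}. Apply \eqref{scale} with $L=\eta_2\kappa^2|H|^{-1/2}$ and $h=\eta_2^2\kappa^4$. If $\eta_2$ and then $\eta_1$ are small enough, the new phase has bounded derivatives and Hessian determinant of modulus at least $\frac12$. The new amplitude is supported in $U'$ and has $C^m$ norm $O(\kappa^{-m})$. The first case now applies.
\end{proof}

\begin{lemma}\label{local}
If $\lambda\ge1$, $\supp b\subset U'$ and $\|b\|_{C^m}\le C_m\lambda^m$ for all $m$, then for $0<\eps<1$
\[
\Big\|\sup_{1\le t\le2}|A_t[g,b]Q_\lambda f|\Big\|_p\le C_\eps\,\lambda^{1/p}N(g,b,\lambda)^{1-\eps}\|f\|_p .
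\]
\end{lemma}

\begin{proof}
The convolution kernel is $t^{-n}b(u)\,\lambda\vartheta(\lambda(x_{n+1}-tg(u)))$, where $u=x'/t-z$ and $\vartheta$ is a Schwartz function. Its $m$th derivative in $t$ has $L^1$ norm $O(\lambda^m)$. For each $x$, apply the Gagliardo--Nirenberg inequality
\[
\sup|F|\le C\|F\|_{p}^{1-\frac1{mp}}\|F\|_{W^{m,p}}^{\frac1{mp}}
\]
on $[1,2]$, with $m$ large. Then use H\"older's inequality in $x$.
\end{proof}

The next lemma is standard. Its proof is the bootstrap argument of [NaStWa].

\begin{lemma}\label{global}
Let $b\ge0$ be bounded, and write $A_t=A_t[g,b]$. Suppose that for some $c>0$
\begin{equation}\label{gain}
\Big\|\sup_{1\le t\le2}|A_tQ_\lambda f|\Big\|_p\le C\lambda^{-c}\|f\|_p,\qquad \lambda=2,4,8,\dots
\end{equation}
Then $\sup_{t>0}|A_tf|$ is bounded on $L^p$.
\end{lemma}

\begin{proof}
For $t\in[2^l,2^{l+1}]$ write $f=Q_{\le2^{-l}}f+\sum_{j\ge1}Q_{2^{j-l}}f$. The first term contributes at most a multiple of the Hardy--Littlewood maximal function. Let $Y$ be the norm of the maximal operator restricted to $|l|\le J$. It is finite by \eqref{gain}. Put
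\[
T_{j,l}f=\sup_{2^l\le t\le2^{l+1}}|A_tQ_{2^{j-l}}f|.
\]
By scaling, the map $(f_l)\mapsto(T_{j,l}f_l)$ has norm at most $C2^{-cj}$ on $L^p(\ell^p)$. It has norm at most $CY$ on $L^p(\ell^\infty)$, because $A_t$ is positive and each $Q_\lambda$ is dominated by the one-dimensional maximal operator in $x_{n+1}$.

Take $f_l=\tilde Q_{2^{j-l}}f$. By Littlewood--Paley theory this sequence has norm at most $C\|f\|_p$ in $L^p(\ell^2)$. If $p\ge2$, we get $Y\le C$ at once. If $p<2$, interpolation gives the bound $C2^{-cjp/2}Y^{1-p/2}$ on $L^p(\ell^2)$, so $Y\le C+CY^{1-p/2}$. In both cases $Y$ is bounded independently of $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
a) Put $v=u_k-u_1^2-\dots-u_{k-1}^2$. The only nonzero $k\times k$ minor of $g''$ is $m(m-1)v^{m-2}(-2mv^{m-1})^{k-1}$. Thus $K_k\approx|v|^e$, which gives \eqref{int} for $\gamma<1/e$. Let $f$ be the characteristic function of $\{|x'|\le3,\ |x_{n+1}|\le2\delta\}$. For $|x'|\le1$ and $1\le x_{n+1}\le2$, the choice $t=x_{n+1}$ gives $M_{k,\alpha}f(x)\ge c\delta^{(1+\alpha e)/m}$. Since $\|f\|_p\approx\delta^{1/p}$, boundedness requires $p\ge m/(1+\alpha e)$.

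b) Fix $j$. Let $f$ be the characteristic function of the box centered at $0$ with sides $C\delta$ in the variables $x_1,\dots,x_{j-1},x_{n+1}$ and sides $C\delta^{1/a_i}$ in the variables $x_i$, $j\le i\le n$. Suppose that $(x_1,\dots,x_{j-1},x_{n+1})$ is near $(0,\dots,0,1)$, and that $|x_i|\le\delta^{1/a_i}$ for $j\le i\le n$. Choose $t$ so that $(x_1,\dots,x_{j-1},0,\dots,0,x_{n+1})\in tS$. This shows that $Mf\ge c\delta^{j-1+\nu_j}$ on a set of measure $c\delta^{\nu_j}$. Since $\|f\|_p^p\approx\delta^{j+\nu_j}$, boundedness requires $p\ge j/(j-1+\nu_j)$. For the last assertion take $j=k+1$ and note that $K_k\approx1$.
\end{proof}

\section{The iteration}

Fix $\alpha\ge0$ and $\zeta\in(1/p,\zeta_0]$, and put $\tau=|\frac2p-1|$.

A \emph{cell} is a triple $B=(c,L,h)$ with
\[
B(U)\subset U,\qquad 0<h\le\tfrac12,\qquad h\|L^{-1}\|\le1 .
\]
In particular $\|L\|\le1$. We call $h$ the height of $B$. Put
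\[
\omega(B)=\big(h^k\|{\textstyle\bigwedge^k}L^{-1}\|^2\big)^\alpha,\qquad e(B)=\omega(B)\,|\det L|\,h^{-\zeta}.
\]
Here $\|\bigwedge^kL^{-1}\|$ is the reciprocal of the product of the $k$ shortest semiaxes of $LU$. Since $g''\circ B=hL^{-T}g_B''L^{-1}$, we have
\begin{equation}\label{weight}
W_g^\alpha\circ B\le\omega(B)\,W_{g_B}^\alpha .
\end{equation}

A \emph{bundle} is a finite set $\F$ of cells, together with a number $r>0$ and points $z_B\in\R^n$, $B\in\F$, at mutual distances at least $10r$. It \emph{fits} $g$ if $|\nabla g-z_B|<r$ on $B(U)$ for each $B\in\F$. Its \emph{cost} is $(\#\F)^\tau\max_{B\in\F}e(B)$. A single cell can always be made into a bundle that fits $g$.

A \emph{cover} consists of finitely many bundles, a number $c_0>0$, and for each of their cells a smooth function $\theta_B\ge0$ supported in $B(U')$, such that $\theta_0=1-\sum\theta_B\ge0$. Its cost is the sum of the costs of its bundles. It \emph{fits} $g$ if its bundles fit $g$ and $W_g>c_0$ on $U'\cap\supp\theta_0$. The set of functions that a given cover fits is open in $C^2(U)$.

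\begin{lemma}\label{orth}
Let the bundle $\F$ fit $g$. Let $\mu,\Lambda\ge1$, and let $b_B$ be supported in $B(U')$ with $\|b_B\|_{C^m}\le C_m\Lambda^m$ for all $m$. Then for all $m>n+1$
\[
N\Big(g,\sum_{B\in\F}b_B,\mu\Big)\le C_*(\#\F)^\tau\max_{B\in\F}N(g,b_B,\mu)+C_{m,\F}\,\mu^{n+1}(\Lambda/\mu)^m,
\]
where $C_*$ depends only on $n$.
\end{lemma}

\begin{proof}
We may take $z=0$. Let $\Pi_B$ be $\tilde Q_\mu$ composed with the multiplier $\chi(|\xi'/\xi_{n+1}+z_B|/2r)$. The multipliers of the $\Pi_B$ have disjoint supports. A linear change of variables shows that the $L^1$ norm of the kernel of $\Pi_B$ depends only on $n$. Interpolation between the exponents $1$, $2$ and $\infty$ gives
\[
\Big(\sum_B\|\Pi_Bf\|_p^p\Big)^{1/p}\le C(\#\F)^{(\frac2p-1)_+}\|f\|_p,\qquad
\Big\|\sum_B\Pi_Bf_B\Big\|_p\le C(\#\F)^{(1-\frac2p)_+}\Big(\sum_B\|f_B\|_p^p\Big)^{1/p}.
\]
So the norm of $\sum_B\Pi_BA_t[g,b_B]Q_\mu\Pi_B$ is bounded by the first term in the statement.

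The multiplier of $A_t[g,b_B]Q_\mu(1-\Pi_B^2)$ is a cutoff with bounded derivatives times
\[
\int e^{-it(\xi'\cdot u+\xi_{n+1}g(u))}\,b_B(u)\,du .
\]
On its support $|\xi|\ge\mu/2$ and $|\xi'+\xi_{n+1}z_B|\ge2r|\xi_{n+1}|$. Hence $|\xi'+\xi_{n+1}\nabla g(u)|\ge c_\F|\xi|$ on $\supp b_B$. By integration by parts, the multiplier and its derivatives of order at most $n+2$ are $O((\Lambda/|\xi|)^m)$. The kernel therefore has $L^1$ norm $O(\mu^{n+1}(\Lambda/\mu)^m)$.
\end{proof}

\begin{theorem}\label{iter}
Let $\G$ be a set of smooth functions on $U$, bounded in every $C^m(U)$. Suppose that there is a finite list of covers, each of cost at most $1/(2C_*)$, with this property: for each $g\in\G$, one of them fits $g$ and has $g_B\in\G$ for all of its cells $B$.

Then for each $g\in\G$ there are smooth functions $V_\delta$ on $U$, $0<\delta\le1$, such that
\[
W_g^\alpha\le V_\delta\le V_{\delta'}\le C\quad(\delta\le\delta'),\qquad V_\delta=1\ \text{ if }\alpha=0 .
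\]
Moreover, if $\psi$ is smooth and supported in $U'$, $\eps>0$, $\lambda\ge1$ and $\lambda\delta\ge\lambda^\eps$, then
\[
N(g,\psi V_\delta,\lambda)\le C\delta^{\zeta-\eps},\qquad \|\psi V_\delta\|_{C^m}\le C_m\lambda^m .
\]
The constants are independent of $g\in\G$, $\delta$ and $\lambda$. They depend on $\psi$ only through bounds for its derivatives.
\end{theorem}

\begin{proof}
Assign one such cover to each element of $\G$. We build a tree whose nodes are strings $T$ of cells, each with a function $g_T\in\G$. The root is the empty string, with $g_\emptyset=g$. The children of $T$ are the strings $TB$, where $B$ is a cell of the cover assigned to $g_T$, and $g_{TB}=(g_T)_B$.

For $T=B_1\cdots B_j$, write also $T=B_1\circ\dots\circ B_j$. Let $h_T$ be the product of the heights, and $\omega_T$ the product of the $\omega(B_i)$. Put $w_T=\sup_UW_g^\alpha\circ T$. Then $w_{TB}\le w_T$, and $w_T\le C\omega_T$ by \eqref{weight}.

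Given $\delta$, stop each branch at the first node with $h_T\le\delta$, and call that node terminal. Every branch has fewer than $\ell=2+\log_2(1/\delta)$ steps. Starting from the terminal nodes, define functions on $U$ by
\[
V_T=w_T\quad(T\text{ terminal}),\qquad
V_T=w_T\theta_0+\sum_B\theta_B\cdot(V_{TB}\circ B^{-1})\quad\text{(otherwise)},
\]
and let $V_\delta=V_\emptyset$. By induction, $W_g^\alpha\circ T\le V_T\le w_T$. Decreasing $\delta$ replaces the constant $w_T$ at some terminal nodes by a smaller function, so it decreases $V_\delta$. This proves the first assertion.

Next, for nonterminal $T$ we have
\begin{equation}\label{deriv}
\|V_T\|_{C^m}+\max_B\|\theta_B\cdot(V_{TB}\circ B^{-1})\|_{C^m}\le C_m\,\omega_T\,(\ell h_T/\delta)^m .
\end{equation}
To see this, expand $V_T$ as a sum of products of cutoffs, one from each level, with coefficients at most $w_T$. A cutoff belonging to a nonterminal descendant $T'$ is composed with an affine map of norm at most $h_T/h_{T'}\le h_T/\delta$. There are at most $\ell^m$ ways of distributing $m$ derivatives among the levels. For each of them, sum from the deepest level upwards. An undifferentiated level contributes a factor at most $1$, since its cutoffs form a partition of unity. A level differentiated $i$ times contributes at most $C_i(h_T/\delta)^i$. This gives \eqref{deriv}. Since $\ell\le C\lambda^\eps\le C\lambda\delta$, the bound for $\|\psi V_\delta\|_{C^m}$ follows.

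Put $\psi_\emptyset=\psi$ and $\psi_{TB}=(\psi_T\theta_B)\circ B$. These functions are supported in $U'$. Since $\|L\|\le1$ for every cell, $\|\psi_T\|_{C^m}\le C_m\ell^m$. We claim that for some $X\le C\ell^C$
\begin{equation}\label{claim}
N(g_T,\psi_TV_T,\lambda h_T)\le X\,\omega_T\,(\delta/h_T)^\zeta
\end{equation}
at every node. At the root, this is the estimate we want.

For terminal $T$, the left side is at most $C\omega_T$, and $\delta/h_T\ge1$. Now let $T$ be nonterminal, and assume \eqref{claim} for its children. Write
\[
\psi_TV_T=w_T\psi_T\theta_0+\sum_Bb_B,\qquad b_B\circ B=\psi_{TB}V_{TB}.
\]
Apply Lemma \ref{nondeg} to the first term, with $\kappa=\min(c_0,1/\ell)$. Since $\lambda h_T\ge h_T/\delta\ge1$, this term contributes at most $C\ell^C\omega_T(\delta/h_T)^\zeta$. By \eqref{scale} and the inductive hypothesis,
\[
N(g_T,b_B,\lambda h_T)\le e(B)\,X\,\omega_T\,(\delta/h_T)^\zeta .
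\]
Apply Lemma \ref{orth} to the amplitudes $b_B/\omega_T$ in each bundle, with $\mu=\lambda h_T$ and $\Lambda=\ell h_T/\delta$. Here $\Lambda/\mu\le\ell\lambda^{-\eps}$ and $\ell\le2+\log_2\lambda$. So for large $m$ the error terms add up to at most $C\omega_T\lambda^{-\zeta}\le C\omega_T(\delta/h_T)^\zeta$. As the cover has cost at most $1/(2C_*)$, we obtain
\[
N(g_T,\psi_TV_T,\lambda h_T)\le\big(C\ell^C+\tfrac12X\big)\,\omega_T\,(\delta/h_T)^\zeta .
\]
The constant $C$ is independent of $T$ and $X$, because the list of covers is finite. Taking $X=2C\ell^C$ completes the induction.
\end{proof}

Covers will be assembled from local pieces. Fix $g$ and a class of cells, to be called admissible. Say that a set is \emph{negligible} if it can be covered by the interiors of the sets $B(U')$, where the cells $B$ are admissible and form finitely many bundles that fit $g$ and have arbitrarily small total cost.

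\begin{lemma}\label{patch}
Let $\{u\in U':W_g(u)=0\}=Z_0\supset Z_1\supset\dots\supset Z_m=\emptyset$ be closed sets. Suppose that each point of $Z_j\setminus Z_{j+1}$ has a negligible neighborhood in $Z_j$. Then there are covers of arbitrarily small cost that fit $g$ and consist of admissible cells.
\end{lemma}

\begin{proof}
Suppose that $Z_{j+1}$ is negligible, and cover it at small cost. The rest of $Z_j$ is a compact subset of $Z_j\setminus Z_{j+1}$, so it lies in finitely many negligible sets. Hence $Z_j$ is negligible, and by descending induction so is $Z_0$. Choose the $\theta_B$ so that their sum is $1$ near $Z_0$. Then $W_g$ has a positive lower bound on $U'\cap\supp\theta_0$.
\end{proof}

\section{General hypersurfaces: the proofs of Theorems \ref{main} and \ref{sis}a)}

Put $\alpha_0=\frac1{k+1}$. In the next two lemmas we assume that $p>\frac{k+1}k$, and also that $p\le2$ if $k\ge2$. We use the definitions of Section 4 with $\alpha=\alpha_0$, and we choose $\zeta\le\zeta_0$ with $\frac1p<\zeta<\frac k{k+1}$. Thus
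\begin{equation}\label{num}
1-\alpha_0-\zeta=k\alpha_0-\zeta>0,\qquad\text{and}\qquad \tau\le1-2\alpha_0\ \text{ if }k\ge2 .
\end{equation}

\begin{lemma}\label{poly}
For any $d,\Gamma\ge1$, the set $\G$ of polynomials of degree at most $d$ with $\sup_U|P|\le\Gamma$ satisfies the hypothesis of Theorem \ref{iter}.
\end{lemma}

\begin{proof}
Fix $P\in\G$, and call a cell admissible if $\sup_U|P_B|<1$. This condition and the condition of fitting are open in $P$, and $\G$ is compact. So it is enough to check the hypothesis of Lemma \ref{patch} for this one polynomial. Constants below may depend on $P$, but not on $h$.

Let $\rho$ be the maximum rank of $P''$ on $\R^n$. Let $Y$ be the set of points of $U'$ where the rank is less than $\min(\rho,k)$. The zero set of $W_P$ in $U'$ is $Y$ if $\rho\ge k$, and is all of $U'$ if $\rho<k$.

\emph{Points of $Y$.} If $Y$ is nonempty, some minor of $P''$ is a nonzero polynomial vanishing on $Y$. Let $Y_j$ be the set of points of $Y$ where this minor vanishes to order at least $j$. These sets are closed, $Y_1=Y$, and $Y_j$ is empty for large $j$. Near a point of $Y_j\setminus Y_{j+1}$, the set $Y_j$ lies in a smooth hypersurface $\Sigma$, namely the zero set of a suitable derivative of order $j-1$. Let $X$ be a small compact neighborhood of the point in $Y_j$.

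Fix a small $\eta>0$ and let $h$ tend to $0$. For $c\in X$, take the cell $(c,L,h)$ with semiaxes $\eta h^{1/2}$ in the directions tangent to $\Sigma$ at $c$, and $h$ in the normal direction. By Taylor's theorem $\sup_U|P_B|\le C\eta^2<1$. Points of $X$ within distance $\eta h^{1/2}/4$ of $c$ are within $C\eta^2h<h/4$ of the tangent plane, so they lie in the interior of $B(U')$. Hence $O(h^{-(n-1)/2})$ of these cells cover $X$. We have
\[
|\det L|\approx h^{(n+1)/2},\qquad \|{\textstyle\bigwedge^k}L^{-1}\|\approx h^{-(k+1)/2},\qquad\omega(B)\approx h^{-\alpha_0}.
\]
Make each cell a bundle by itself. The total cost is $O(h^{1-\alpha_0-\zeta})$, so $X$ is negligible.

\emph{Points of $U'\setminus Y$ when $\rho<k$.} Near such a point $u_0$, the map $\nabla P$ has constant rank $\rho$. Its image is locally a $\rho$-dimensional manifold, and its fibers are manifolds with tangent spaces $\ker P''(u)$. Since $P''(u)$ is symmetric, this kernel is the normal space to the image at $\nabla P(u)$. It is therefore constant along each fiber, and the fibers are open pieces of affine subspaces. This observation is classical; see [HaNi].

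Choose orthonormal coordinates $(s,v)\in\R^\rho\times\R^{n-\rho}$ centered at $u_0$, with $\ker P''(u_0)=\{s=0\}$. For small $s$, the fiber through $(s,0)$ is $\{(s+F(s)v,v)\}$, where $F$ is a smooth matrix function. These fibers fill a neighborhood of $u_0$, and $s\mapsto\nabla P(s,0)$ is bi-Lipschitz.

Fix small constants $\eta'\ll\eta$. For $s\in\eta'h^{1/2}\mathbf Z^\rho$ with $|s|\le\eta$, take the cell of height $h$ with
\[
c=(s,0),\qquad L(u',u'')=\eta\,\big(h^{1/2}u'+F(s)u'',\ u''\big).
\]
There are $O(h^{-\rho/2})$ such cells. The interior of $B(U')$ contains $(s'+F(s')v,v)$ whenever $|s'-s|\le\sqrt n\,\eta'h^{1/2}$ and $|v|\le\eta/4$. So these interiors cover a neighborhood of $u_0$ that is independent of $h$.

Each $B(U)$ lies within distance $\eta h^{1/2}$ of the fiber through $c$. On that fiber, $P$ and $\nabla P$ agree with the affine approximation at $c$ and its gradient. Hence $\sup_U|P_B|\le C\eta^2<1$, and $|\nabla P-\nabla P(c)|\le Ch^{1/2}$ on $B(U)$. By the bi-Lipschitz property, the cosets of a sublattice of bounded index divide the cells into $O(1)$ bundles that fit $P$, with $z_B=\nabla P(c)$. This time
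\[
|\det L|\approx h^{\rho/2},\qquad\|{\textstyle\bigwedge^k}L^{-1}\|\approx h^{-\rho/2},\qquad\omega(B)\approx h^{(k-\rho)\alpha_0}.
\]
The total cost is at most a constant times
\[
h^{-\rho\tau/2}\,h^{(k-\rho)\alpha_0}\,h^{\rho/2}\,h^{-\zeta}=h^{k\alpha_0-\zeta}\,h^{\rho(1-2\alpha_0-\tau)/2}.
\]
This tends to $0$ by \eqref{num}; note that $\rho=0$ if $k=1$.
\end{proof}

Let $\Phi$ be the convolution of the Poisson kernel on $\R$ with a nonzero nonnegative Schwartz function whose Fourier transform is supported in $[-1,1]$. Then $\Phi(s)\approx(1+s^2)^{-1}$. Let $\Phi_\lambda f$ be the convolution of $f$ with $\lambda\Phi(\lambda\,\cdot)$ in the variable $x_{n+1}$. For $f\ge0$ and $\mu\le\lambda$, the semigroup property of the Poisson kernel gives
\begin{equation}\label{pos}
Q_{\le\lambda}\Phi_\lambda f=\Phi_\lambda f,\qquad|Q_{\le\mu}\Phi_\lambda f|\le C\Phi_\mu f .
\end{equation}
Also, a vertical shift by $O(1/\lambda)$ changes $\Phi_\lambda f$ by at most a bounded factor.

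\begin{lemma}\label{thick}
For every smooth $g$ and every $\eps>0$, and for all $\lambda\ge1$ and $f\ge0$,
\[
\Big\|\sup_{1\le t\le2}A_t[g,\psi W_g^{\alpha_0}]\Phi_\lambda f\Big\|_p\le C_\eps\lambda^\eps\|f\|_p .
\]
\end{lemma}

\begin{proof}
With any bounded amplitude, the operator has the trivial bound $C\lambda$. Indeed, for all $t\in[1,2]$ its kernel is supported in $|x'|\le C$ and is at most $C\lambda(1+x_{n+1}^2)^{-1}$.

First let $g=P$ belong to the class of Lemma \ref{poly}. Fix a large integer $I$. Changing $\lambda$ by a bounded factor, we may assume that $\lambda=R^I$, where $R$ is a power of $2$. For $2\le i\le I$ let $\delta_i=R^{2-i}$ and $b_i=\psi V_{\delta_i}$, with $V_\delta$ as in Theorem \ref{iter}. Put
\[
F_i=\sup_{1\le t\le2}A_t[P,b_i]\Phi_{R^i}f .
\]
The function to be estimated is at most $F_I$, and the trivial bound gives $\|F_2\|_p\le CR^2\|f\|_p$. For $i\ge3$, \eqref{pos} and the inequality $0\le b_i\le b_{i-1}$ give
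\[
F_i\le CF_{i-1}+\sum_{\substack{R^{i-1}<\mu\le R^i\\ \mu\text{ dyadic}}}\ \sup_{1\le t\le2}\big|A_t[P,b_i]Q_\mu\Phi_{R^i}f\big| .
\]
In this sum $\mu\delta_i\ge R\ge\mu^{1/I}$, so Theorem \ref{iter} and Lemma \ref{local} apply. Since $\zeta>1/p$, each term has norm at most $C(\mu\delta_i)^{1/p}\|f\|_p\le CR^2\|f\|_p$. After $I-2$ steps we get $\|F_I\|_p\le C_IR^3\|f\|_p=C_I\lambda^{3/I}\|f\|_p$, uniformly in $P$.

For general $g$, cover $U'$ by $O(\lambda^{n\eps})$ balls of radius $\frac12\lambda^{-\eps}$ centered in $U'$. On each ball, $g$ is within $C\lambda^{-k-1}$ in $C^2$ of a Taylor polynomial $P$. The degree and coefficients of $P$ are bounded in terms of $\eps$ and $g$. On that ball $W_g^{\alpha_0}\le W_P^{\alpha_0}+C\lambda^{-1}$, so its contribution is at most
\[
CA_t[P,\psi W_P^{\alpha_0}]\Phi_\lambda f+C\lambda^{-1}A_t[P,\psi]\Phi_\lambda f .
\]
Use the polynomial case for the first term and the trivial bound for the second. Summing over the balls gives $C\lambda^{(n+1)\eps}$, and $\eps$ is arbitrary.
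\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts a) and b) are the cases $\gamma=0$ and $\alpha=0$ of c). So let $\alpha,\gamma,p$ be as in c), and write $W=W_g$. By Lemma \ref{global}, it is enough to prove \eqref{gain} for $b=\psi W^\alpha$. Put $\kappa=\lambda^{-\eta}$ and
\[
b'=b\,\chi(W/\kappa),\qquad b''=b-b' .
\]
Since $W$ is the length of a smooth vector function, $\|b''\|_{C^m}\le C_m\kappa^{-m}$. Also $W\ge\kappa$ on $\supp b''$. If $\eta>0$ is fixed small enough, Lemmas \ref{nondeg} and \ref{local} give \eqref{gain} for $b''$.

To treat $b'$, choose $p_1<p$ slightly larger than $\frac{k+1}k$, and put $q=p/p_1$. By \eqref{range} we can arrange that $q(\alpha+\gamma)>\alpha_0+\gamma$. This says that $s=(q\alpha-\alpha_0)/(q-1)$ satisfies $s+\gamma>0$. We have $|Q_\lambda f|^q\le C\Phi_\lambda(|f|^q)$. Hence, by H\"older's inequality,
\[
|A_t[g,b']Q_\lambda f|\le C\Big(A_t[g,\psi W^{\alpha_0}]\Phi_\lambda(|f|^q)\Big)^{1/q}\Big(\int_{0<W\le2\kappa}W^s\psi\,du\Big)^{1-1/q}.
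\]
The set $\{W=0\}$ makes no contribution: either $\alpha>0$, or $\gamma>0$ and the set is null for $\psi\,du$. By \eqref{int}, the last integral is at most $C\kappa^{s+\gamma}$. Lemma \ref{thick} with exponent $p_1$ now gives
\[
\Big\|\sup_{1\le t\le2}|A_t[g,b']Q_\lambda f|\Big\|_p\le C_\eps\,\lambda^{\eps-\eta(s+\gamma)(1-1/q)}\|f\|_p .
\]
For small $\eps$ this is \eqref{gain} for $b'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sis}a)]
Majorize the characteristic function of an interval by a nonnegative band-limited function. For every unit vector $v$, every $c\in\R$ and $0<\kappa\le1$, \eqref{decay} then gives
\begin{equation}\label{slab}
\int_{|s\cdot v-c|\le\kappa}\phi\,d\sigma\le C\kappa\int_{|r|\le1/\kappa}|\widehat{\phi\,\sigma}(rv)|\,dr\le C\kappa^\beta .
\end{equation}
This bound passes to each piece of a nonnegative partition of unity.

Take $k=1$, so that $W_g=|g''|$. Cover $U'$ by $O(\kappa^{-n\eps})$ balls of radius $\frac12\kappa^\eps$ centered in $U'$. On each ball $J$, the function $g$ is within $C\kappa$ in $C^2$ of a polynomial $P$ whose degree depends only on $\eps$. Thus $J\cap\{W_g\le\kappa\}$ lies in $E=\{u\in J:|P''(u)|\le C\kappa\}$.

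We use two standard facts about a semialgebraic subset of the unit ball [YoCo, Chapter 4]. The number of its connected components is bounded, and any two points of one component can be joined inside it by a path of bounded length. Both bounds depend only on $n$ and on the number and degrees of the defining polynomials.

Fix a point $u_0$ in a component of $E$. Integrating along such paths gives $|\nabla P-\nabla P(u_0)|\le C\kappa$ on that component. Integrating once more shows that $P$, and hence $g$, is within $C\kappa$ of an affine function there. Apply \eqref{slab} to each component and sum. We get
\[
\int_{W_g\le\kappa}\psi\,du\le C_\eps\kappa^{\beta-n\eps}.
\]
So \eqref{int} holds for $k=1$ and every $\gamma<\beta$. Theorem \ref{main}b) gives boundedness for $p>2+1/\beta$.
\end{proof}

\section{Convex hypersurfaces: the proofs of Theorems \ref{convex} and \ref{sis}b)}

We may assume that $g$ is convex and that $y$ corresponds to $u=0$. Put $H(u)=g(u)-g(0)-\nabla g(0)\cdot u$. Since $H$ is convex and nonnegative, the vectors $v$ with $H(tv)=O(|t|^{m+1})$ form a subspace for each $m$, as in [Sc]. By the definition of the multitype, we can choose linear coordinates in which this subspace is spanned by the coordinate vectors $e_j$ with $a_j>m$. Put $E_j=\operatorname{span}(e_1,\dots,e_j)$. By compactness, if $a_j<\infty$ and $x$ is near $0$, then
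\begin{equation}\label{flag}
\sum_{i=2}^{a_j}|\partial_v^ig(x)|\ge c|v|^{a_j}\qquad(v\in E_j,\ |v|\le1).
\end{equation}
After a dilation, we may assume that convexity and \eqref{flag} hold on $3U$.

By Lemmas \ref{local} and \ref{global}, Theorem \ref{convex} follows once we show that
\begin{equation}\label{goal}
N(g,\psi,\lambda)\le C\lambda^{-\zeta'}\qquad\text{for some }\zeta'>1/p .
\end{equation}
By \eqref{slice}, we may freeze the variables with $a_j=\infty$. Discarding them does not change the right side of \eqref{iss}. So from now on $n\ge1$ and $a=a_n<\infty$. We must prove \eqref{goal} uniformly over a family $\mathcal S$ of convex functions on $2U$ that is bounded in every $C^m$ and satisfies \eqref{flag} with a fixed $c$.

We use Section 4 with $k=n$ and $\alpha=0$. Note that \eqref{iss} includes $p>\frac{n+1}n$. Choose $\zeta\in(1/p,\zeta_0]$ with
\begin{equation}\label{numc}
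\zeta<\nu_{\rho+1}+\tfrac12\rho(1-\tau),\qquad0\le\rho<n .
\end{equation}
This is possible because the right side exceeds $1/p$. For $p\le2$, or for $\rho=0$, that is the condition with $j=\rho+1$ in \eqref{iss}. For $p>2$ and $\rho\ge1$, the right side equals $\nu_{\rho+1}+\rho/p$.

Put $\Delta_g(x,v)=\sum_{i=2}^a|\partial_v^ig(x)|$. Call $g$ \emph{normalized} if $g(0)=0$, $\nabla g(0)=0$, and
\[
c_1\le\Delta_g(0,w)\le1\qquad\text{for all unit vectors }w .
\]
Call it \emph{strictly normalized} if both inequalities are strict. The constant $c_1=c_1(n,a)$ is chosen in the next proof. The ellipsoids in the lemma are essentially the caps of [BrNaWa].

\begin{lemma}\label{john}
Let $g$ be smooth and convex on $2U$, with $\Delta_g(x,v)\ge c|v|^a$ for $x\in U'$ and $|v|\le1$. Let $h$ be small in terms of $c$ and $\|g\|_{C^{a+1}}$. Then each $x\in U'$ is the center of a cell $B=(x,L,h)$ such that $g_B$ is strictly normalized. All semiaxes of $LU$ are at least $c'h^{1/2}$.
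\end{lemma}

\begin{proof}
The function $G(v)=g(x+v)+g(x-v)-2g(x)$ is even and convex. By convexity, $G(v)$ is within a factor $2$ of
\[
\sup_{|t|\le1}|g(x+tv)-g(x)-t\partial_vg(x)| .
\]
Apply Taylor's theorem in $t$. The remainder is $O(|v|^{a+1})$, which is small compared with $\Delta_g(x,v)$ when $v$ is small. So for $|v|\le r_0$
\[
C_a^{-1}\Delta_g(x,v)\le G(v)\le C_a\Delta_g(x,v),
\]
where $C_a$ depends only on $a$.

For small $h$, the set $\{G\le h/(2C_a)\}$ is a symmetric convex body inside $\{|v|<r_0\}$. By John's theorem it lies between $LU$ and $\sqrt n\,LU$ for some $L$. For unit vectors $w$ this gives
\[
n^{-a/2}\,h/(2C_a^2)\le\Delta_g(x,Lw)\le h/2 .
\]
Since $\Delta_{g_B}(0,w)=\Delta_g(x,Lw)/h$, we may take $c_1=n^{-a/2}/(4C_a^2)$. Finally, $c|v|^a\le\Delta_g(x,v)\le C|v|^2$ gives $c'h^{1/2}\le|Lw|\le Ch^{1/a}$. So $B$ is a cell when $h$ is small.
\end{proof}

Let $\mathcal P$ be the set of normalized convex polynomials $P$ on $\R^n$ of degree at most $a$ with the following property. There are subspaces $E_1'\subset\dots\subset E_n'$, with $\dim E_j'=j$, such that $\partial_v^{a_j+1}P\equiv0$ for all $v\in E_j'$. The set $\mathcal P$ is compact.

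\begin{lemma}\label{cvx}
For each $P\in\mathcal P$ there are covers of arbitrarily small cost that fit $P$ and have $P_B$ strictly normalized for all of their cells.
\end{lemma}

\begin{proof}
First, $P$ is not affine on any line. Otherwise, after subtracting a linear function, $P(x+tv)$ would be constant in $t$. Then $P(tv)\le\frac12P(x+2tv)+\frac12P(-x)$ would be convex and bounded above, hence constant. This contradicts the normalization. It follows that $P$ is strictly convex, so $\nabla P$ is injective. By compactness it also follows that
\begin{equation}\label{flagP}
\Delta_P(x,v)\ge c|v|^{a_j}\qquad(x\in U,\ v\in E_j',\ |v|\le1).
\end{equation}

The set $Z_0=U'\cap\{\det P''=0\}$ is compact and semialgebraic. Given such a set $Z_j$, there is a closed semialgebraic subset $Z_{j+1}$ of smaller dimension with the following property [BoCoRo]. The set $Z_j\setminus Z_{j+1}$ is a smooth manifold, and both the rank of $P''$ and the rank of the restriction of $\nabla P$ are locally constant on it. We apply Lemma \ref{patch} to the resulting chain, calling a cell admissible if $P_B$ is strictly normalized.

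Let $X$ be a small compact neighborhood of a point in $Z_j\setminus Z_{j+1}$, and let $\rho<n$ be the rank of $P''$ on $X$. The restriction of $\nabla P$ is injective and has constant rank, so it is an immersion. Thus $\dim X\le\rho$, and $\nabla P$ is bi-Lipschitz on $X$. We may also assume that, on $X$, the form $P''$ is uniformly positive definite on a fixed $\rho$-dimensional subspace.

For $x\in X$ take the cell $(x,L,h)$ of Lemma \ref{john}, with semiaxes $r_1\le\dots\le r_n$. We have $\Delta_P(x,v)\le h$ on $LU$, and every $i$-dimensional subspace contains a vector of $LU$ of length at least $r_i$. Hence $r_i\le Ch^{1/a_i}$ by \eqref{flagP}, and $r_i\le Ch^{1/2}$ for $i\le\rho$. Therefore
\[
|\det L|\le Ch^{\rho/2+\nu_{\rho+1}} .
\]
Moreover $\nabla P(x+Lu)-\nabla P(x)=hL^{-T}\nabla P_B(u)=O(h^{1/2})$ for $u\in U$, because $P_B$ is a normalized polynomial of degree at most $a$.

Let $x$ run over a maximal $\eta h^{1/2}$-separated subset of $X$, with $\eta$ small. We obtain $O(h^{-\rho/2})$ cells, and the interiors of the sets $B(U')$ cover $X$. By the bi-Lipschitz property, these cells can be divided into $O(1)$ bundles that fit $P$. Their total cost is
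\[
O\big(h^{-\rho\tau/2}\,h^{\rho/2+\nu_{\rho+1}}\,h^{-\zeta}\big),
\]
which tends to $0$ by \eqref{numc}. So $X$ is negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
By Lemma \ref{cvx} and compactness, there are an open neighborhood $\mathcal O$ of $\mathcal P$ in $C^a(U)$ and a finite list of covers, each of cost at most $1/(2C_*)$, with this property. For every function in $\mathcal O$, one of the covers fits it and has only cells that rescale it to normalized functions.

Let $\G$ be the set of all normalized functions $g_B$, where $g\in\mathcal S$ and $B$ is a cell of height at most $h_0$. For such a function and a unit vector $w\in L^{-1}E_j$, \eqref{flag} gives
\begin{equation}\label{small}
|Lw|\le Ch^{1/a_j},\qquad\text{and hence}\qquad|\partial_w^{a_j+1}g_B|\le Ch^{1/a_j}\ \text{ on }B^{-1}(2U).
\end{equation}
In particular $\|L\|\le Ch^{1/a}$, so all derivatives of $g_B$ of order greater than $a$ are $O(h^{1/a})$. The lower derivatives at $0$ are bounded by the normalization. Thus $\G$ is bounded in every $C^m(U)$.

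We claim that $\G\subset\mathcal O$ if $h_0$ is small. Take any sequence of such functions with $h\to0$. Their domains $B^{-1}(2U)$ exhaust $\R^n$. Along a subsequence, the functions converge locally with all derivatives to a normalized convex polynomial of degree at most $a$, and the subspaces $L^{-1}E_j$ converge. By \eqref{small} the limit belongs to $\mathcal P$. This proves the claim.

The composition of two cells, with the product of their heights, is again a cell, and $(g_B)_{B'}=g_{B\circ B'}$. So $\G$ satisfies the hypothesis of Theorem \ref{iter}. Here $V_\delta=1$. Taking $\delta=\lambda^{\eps-1}$ with $\eps$ small, we obtain \eqref{goal} uniformly on $\G$.

Finally, take $h_0$ small enough for Lemma \ref{john} to apply to every $g\in\mathcal S$. Split $\psi$ into finitely many pieces supported in balls of radius $\frac12c'h_0^{1/2}$ centered in $U'$. Each piece is supported in some $B(U')$ with $g_B\in\G$ and with $B$ of height $h_0$. Now \eqref{scale} gives \eqref{goal} uniformly on $\mathcal S$.
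\end{proof}

\begin{proof}[Proof of Theorem \ref{sis}b)]
Return to the original $n$ variables. For every $m\ge2$, the convex set $\{H\le\kappa\}$ contains the points $\pm c\kappa^{1/\min(a_j,m)}e_j$. Its volume is therefore at least $c_\eps\kappa^{\nu_1+\eps}$ for every $\eps>0$, and this much volume lies as close to $0$ as we like when $\kappa$ is small. Since $\phi(y)>0$, \eqref{slab} gives $\beta\le\nu_1$. In particular $a_1<\infty$. The terms with $j\ge2$ in \eqref{iss} are at most $2$. So the right side of \eqref{iss} is at most $\max(2,1/\nu_1)\le1/\beta$, and Theorem \ref{convex} applies.
\end{proof}

\section{References}
{\parindent=0pt\parskip=3pt\small

[BoCoRo] J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, Berlin, 1998.

[Bo] J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Anal. Math. {\bf47} (1986), 69--85.

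[BrNaWa] J. Bruna, A. Nagel, and S. Wainger, \emph{Convex hypersurfaces and Fourier transforms}, Ann. of Math. {\bf127} (1988), 333--365.

[BuDeIkMu] S. Buschenhenke, S. Dendrinos, I. Ikromov, and D. M\"uller, \emph{Estimates for maximal functions associated to hypersurfaces in $\R^3$ with height $h<2$: Part I}, Trans. Amer. Math. Soc. {\bf372} (2019), 1363--1406.

[BuIkMu] S. Buschenhenke, I. Ikromov, and D. M\"uller, \emph{Estimates for maximal functions associated to hypersurfaces in $\R^3$ with height $h<2$: Part II}, arXiv:2209.07352.

[CoDiMaMu] M. Cowling, S. Disney, G. Mauceri, and D. M\"uller, \emph{Damping oscillatory integrals}, Invent. Math. {\bf101} (1990), 237--260.

[G] M. Greenblatt, \emph{Maximal averages over hypersurfaces and the Newton polyhedron}, arXiv:1002.0109.

[Gr] A. Greenleaf, \emph{Principal curvature and harmonic analysis}, Indiana Univ. Math. J. {\bf30} (1981), 519--537.

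[HaNi] P. Hartman and L. Nirenberg, \emph{On spherical image maps whose Jacobians do not change sign}, Amer. J. Math. {\bf81} (1959), 901--920.

[IkKeMu] I. Ikromov, M. Kempe, and D. M\"uller, \emph{Estimates for maximal functions associated with hypersurfaces in $\R^3$ and related problems of harmonic analysis}, Acta Math. {\bf204} (2010), 151--271.

[IoSa1] A. Iosevich and E. Sawyer, \emph{Oscillatory integrals and maximal averages over homogeneous surfaces}, Duke Math. J. {\bf82} (1996), 103--141.

[IoSa2] A. Iosevich and E. Sawyer, \emph{Maximal averages over surfaces}, Adv. Math. {\bf132} (1997), 46--119.

[IoSaSe] A. Iosevich, E. Sawyer, and A. Seeger, \emph{On averaging operators associated with convex hypersurfaces of finite type}, J. Anal. Math. {\bf79} (1999), 159--187.

[LeO] S. Lee and S. Oh, \emph{Damping oscillatory integrals of convex analytic functions}, arXiv:2505.15492.

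[LiY] J. Li and T. Yang, \emph{Decoupling for smooth surfaces in $\R^3$}, arXiv:2110.08441.

[Ma] G. Marletta, \emph{Maximal functions with mitigating factors in the plane}, J. London Math. Soc. {\bf59} (1999), 647--656.

[MocSeSo] G. Mockenhaupt, A. Seeger, and C. Sogge, \emph{Wave front sets, local smoothing and Bourgain's circular maximal theorem}, Ann. of Math. {\bf136} (1992), 207--218.

[NaSeWa] A. Nagel, A. Seeger, and S. Wainger, \emph{Averages over convex hypersurfaces}, Amer. J. Math. {\bf115} (1993), 903--927.

[NaStWa] A. Nagel, E. Stein, and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. {\bf75} (1978), 1060--1062.

[O] S. Oh, \emph{Maximal estimates for averages over degenerate hypersurfaces}, arXiv:2501.00858.

[Sc] H. Schulz, \emph{Convex hypersurfaces of finite type and the asymptotics of their Fourier transforms}, Indiana Univ. Math. J. {\bf40} (1991), 1267--1275.

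[So] C. Sogge, \emph{Maximal operators associated to hypersurfaces with one nonvanishing principal curvature}, in Fourier analysis and partial differential equations, CRC, Boca Raton, 1995, 317--323.

[SoSt] C. Sogge and E. Stein, \emph{Averages of functions over hypersurfaces in $\R^n$}, Invent. Math. {\bf82} (1985), 543--556.

[St] E. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. {\bf73} (1976), 2174--2175.

[YoCo] Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. {\bf1834}, Springer, Berlin, 2004.

}
\end{document}
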